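\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\Id{{\rm Id}}
\def\tr{\operatorname{tr}}
\def\Lip{\operatorname{Lip}}
\def\eps{\varepsilon}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\cG{\mathcal G}

\begin{document}

\title{Covering and polarization in high dimensions:\\ ball coverings of $\RR^d$ have density at least $(2-o(1))d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the constants that govern optimal covering and maximal Riesz polarization of the sphere $S^d$ by a large number of points. We prove that every covering of $\RR^d$ by equal balls has density at least $(2-o(1))d$ as $d\to\infty$, with no assumption on its structure or multiplicity. The simplex bound of Coxeter, Few, and Rogers (1959) gives $(e^{-3/2}+o(1))d$, where $e^{-3/2}=0.223\ldots$. The same argument yields an explicit upper bound for the Riesz $s$-polarization constant when $s/d>1$ is fixed. The proof constructs an uncovered point as the endpoint of a controlled martingale.
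\end{abstract}

\noindent Keywords: optimal covering problem, covering density, maximal polarization, Riesz potential, sphere, simplex bound

\section{Introduction}

For an $N$-point configuration $\omega_N$ in a compact set $A$ and $s>0$, put
$$
P_s(\omega_N,A):=\min_{x\in A}\sum_{p\in\omega_N}|x-p|^{-s},\qquad
\rho(\omega_N,A):=\max_{x\in A}\min_{p\in\omega_N}|x-p|.
$$
Let $\mathcal P_s(A,N)$ be the largest value of the first quantity (the maximal polarization) and $\rho_N(A)$ the smallest value of the second (the optimal covering radius). Borodachov \cite{Bor} showed that a regular simplex maximizes the polarization of $d+1$ points on $S^{d-1}$ for a wide class of potentials, and gave a short proof of its covering optimality. A stronger extremal property of the simplex was recently obtained in \cite{JLTW}.

When $N$ is large, both problems are governed by constants independent of the set. Denote by $V_d$ the volume of the unit ball in $\RR^d$, by $\mathcal H_d$ the $d$-dimensional measure, and by $\Theta_d$ the least density of a covering of $\RR^d$ by equal balls. If $A=S^d$ or $A=[0,1]^d$ and $s>d$, then
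\begin{equation}\label{limits}
\lim_{N\to\infty}\frac{\mathcal P_s(A,N)}{N^{s/d}}=\frac{\sigma_{s,d}}{\mathcal H_d(A)^{s/d}},\qquad
\lim_{N\to\infty}N\rho_N(A)^d=\frac{\Theta_d\mathcal H_d(A)}{V_d},\qquad
\lim_{s\to\infty}\sigma_{s,d}^{d/s}=\frac{V_d}{\Theta_d}.
\end{equation}
The first relation, which defines $\sigma_{s,d}$, is due to Borodachov, Hardin, Reznikov, and Saff \cite{BHRS}. For the other two, see Reznikov, Saff, and Volberg \cite{RSV}.

\begin{problem}\label{P1}
{\rm Determine the behavior, as $d\to\infty$, of $\Theta_d$ and of $\sigma_{\gamma d,d}$ for fixed $\gamma>1$.}
\end{problem}

Rogers proved that $\Theta_d\leq(1+o(1))d\ln d$, see \cite{Rog}, and Dumer \cite{Dum} halved this estimate. In the other direction, Coxeter, Few, and Rogers \cite{CFR} compared every Delaunay cell with a regular simplex and obtained
\begin{equation}\label{cfr}
\Theta_d\geq (e^{-3/2}+o(1))\,d.
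\end{equation}
Another proof of \eqref{cfr} was given by Chen \cite{Che}. This bound is quoted as the best known one by Bukh, Gao, Liu, Pikhurko, and Sun \cite{BGLPS}, and for lattice coverings by Li and Liu \cite{LL}. Convex bodies whose covering density has order $d\ln d$ were recently constructed in \cite{OAI}, but that result does not concern the ball.

In this paper we replace the constant in \eqref{cfr} by $2$, which is about nine times larger, and prove a corresponding bound for polarization. We do not decide whether $\Theta_d/d$ is bounded.

\section{Main results}

Our contribution to Problem \ref{P1} consists of the following statements.

\begin{theorem}\label{cover}
We have $\ \liminf\limits_{d\to\infty}\Theta_d/d\geq 2$.
\end{theorem}

In view of \eqref{limits}, this has an immediate consequence for the sphere.

\begin{corollary}
As $d\to\infty$,
$$
\lim_{N\to\infty}N\rho_N(S^d)^d\geq(2-o(1))\,\frac{d\,\mathcal H_d(S^d)}{V_d},\qquad
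\lim_{s\to\infty}\sigma_{s,d}^{d/s}\leq(1+o(1))\frac{V_d}{2d}.
$$
\end{corollary}

For $\gamma>1$, let
$$
\Phi(\gamma):=\int_0^{1/2}4te^{-\gamma t}\,dt+2^{\gamma-1}\int_0^{1/2}t^{\gamma-2}e^{-\gamma t}\,dt.
$$

\begin{theorem}\label{polar}
For every fixed $\gamma>1$, we have $\sigma_{\gamma d,d}\leq(\Phi(\gamma)+o(1))\,V_d^{\gamma}\,(2d)^{1-\gamma}$ as $d\to\infty$.
\end{theorem}

Both theorems follow from the existence of one suitable point. A periodic configuration is a finite union of translates of a lattice, with repetitions allowed.

\begin{theorem}\label{hole}
Let $0<c<2$, $\gamma>1$, and $b>0$. If $d$ is sufficiently large, then for every periodic configuration $\omega\subset\RR^d$ with $cd/V_d$ points per unit volume, there is a point $x\in\RR^d$ such that
$$
\min_{p\in\omega}|x-p|^d\geq e^{-b}\qquad\text{and}\qquad\sum_{p\in\omega}|x-p|^{-\gamma d}\leq(c\,\Phi(\gamma)+b)\,d.
$$
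\end{theorem}

A diffusing point drifts away from every center at a rate given by the trace of its covariance. We keep this trace almost maximal while lowering the variance in the directions of the nearest centers. This is impossible if those directions form, say, an orthonormal basis. The main work is to show that, near a well chosen starting point, no configuration keeps such a structure as the point moves. The starting point is found in Section \ref{start} and the covariance in Section \ref{cov}. The martingale is run in Section \ref{proofs}.

Several ideas come from other settings. Random walks with a covariance adapted to the nearly violated constraints are due to Bansal \cite{Ban} and to Lovett and Meka \cite{LM}. For random constraints, incremental methods were developed by Subag \cite{Sub} and by El Alaoui and Sellke \cite{ES}. A stochastic control problem in which lowering a standard deviation from $1$ to $s$ costs $(1-s)^2$ appears in work of Huang, Sellke, and Sun on algorithmic thresholds for the random perceptron. Section \ref{cov} proves a substitute for the Marchenko--Pastur equation \cite{MP} for vectors that are not random. It uses conditioning on a small sample, as in the pinning lemma \cite{Mon,RT}, and is close in spirit to freeness over the diagonal \cite{ACDGM}.

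\section{Choice of a starting point}\label{start}

Suppose that Theorem \ref{hole} fails for infinitely many $d$. Fix a counterexample $\omega$ for each of them and a free ultrafilter on these dimensions. All limits in $d$, and the words ``for large $d$'', refer to this ultrafilter. The letter $C$ stands for absolute constants, and $\|\cdot\|_{\rm tr}$ and $\|\cdot\|_F$ are the trace and Frobenius norms.

Let $0<\eta<1/20$ and let $g$ be a standard normal variable. Put
$$
k(t):=\frac{\eta}{\pi\cosh\eta t},\qquad f(t):=e^{-t}k(t),\qquad\psi_T(t):=\EE f(t+T/2+\sqrt T g).
$$
The function $f$, and hence every $\psi=\psi_T$, satisfies
\begin{equation}\label{psi}
|\psi'+\psi|\leq\eta\psi,\qquad|\psi''-\psi|\leq3\eta\psi,\qquad\int_\RR\psi(t)e^t\,dt=1.
\end{equation}
In particular, $\psi_T$ is decreasing and convex. By Jensen's inequality,
\begin{equation}\label{psilow}
\psi_T(t)=e^{-t}\,\EE k(t-T/2+\sqrt Tg)\geq\frac\eta\pi\exp\bigl(-t-\eta|t-T/2|-\eta\sqrt T\bigr).
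\end{equation}

We first pass to a finite family of directions. The next lemma is proved in the Appendix.

\begin{lemma}\label{local}
Let $T_d:=\ln^2d$. For large $d$, there is a point $y\in\RR^d$ with the following property. Let $p_i$ be the points of $\omega$ with $|p_i-y|\leq1+d^{-2/5}$, and let
$$
u_i:=\frac{p_i-y}{|p_i-y|},\qquad a_i:=\frac{d\,(|p_i-y|^2-1)}{2|p_i-y|}.
$$
Then $a_i\geq-2\ln d$ and $u_i\cdot u_j\geq-d^{-1/20}$ for all $i,j$, and $\sum_i\psi_{T_d}(a_i)\leq(c+o(1))d$. The sum of $|p-y|^{-\gamma d}$ over the remaining points of $\omega$ is at most $\exp(-d^{0.58})$.
\end{lemma}

Define the {\it levels}
$$
\ell_i(x):=a_i-u_i\cdot x+\frac{|x|^2}{2d}.
$$
If $|x|^2\leq2T_dd$, then $|p_i-y-x/d|^d=\exp\bigl((1+o(1))\ell_i(x)+o(1)\bigr)$ uniformly in $i$. The remaining points satisfy $|p-y-x/d|\geq(1-d^{-0.45})|p-y|$, so they contribute $o(1)$ to the potential at $y+x/d$. Since $\Phi$ is continuous, we may decrease $\gamma$ slightly and take $b$ small. It then suffices to find $x$ with
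\begin{equation}\label{goal}
|x|^2\leq2T_dd,\qquad\min_i\ell_i(x)\geq-3b,\qquad\sum_ie^{-\gamma\ell_i(x)}\leq(c\,\Phi(\gamma)+O_\gamma(b))\,d.
\end{equation}

Given a matrix $\Sigma\succeq0$ and a set of indices $J$, let $\Sigma^J:=\Sigma^{1/2}\Pi\Sigma^{1/2}$, where $\Pi$ projects onto the orthogonal complement of $\{\Sigma^{1/2}u_j:j\in J\}$. Then
\begin{equation}\label{freeze}
0\preceq\Sigma^J\preceq\Sigma,\qquad\Sigma^Ju_j=0\quad(j\in J),\qquad\tr\Sigma^J\geq\tr\Sigma-\|\Sigma\|\,|J|.
\end{equation}
We call the passage from $\Sigma$ to $\Sigma^J$ {\it freezing} the indices in $J$.

A point $x$ is {\it $T$-admissible} if $|x|^2\leq2(T_d-T)d$ and $\ell_i(x)\geq-T/4$ for all $i$. The origin is $T_d$-admissible. Put
$$
A_T(x):=\sum_i\psi_T(\ell_i(x))\,u_iu_i^\top,\qquad F_T(x):=\frac1d\tr A_T(x).
$$
We write $o_T(1)$ for a quantity that tends to zero when first $d\to\infty$ and then $T\to\infty$, with $\eta$ fixed and uniformly in the other data.

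\begin{lemma}\label{step}
Let $2T\leq T'\leq T_d$ and $L:=T'-T$. Let $x$ be $T'$-admissible with $F_{T'}(x)\leq3$, let $P$ be an orthogonal projection of rank $qd$, and let $0\leq\lambda\leq1$. There is a random vector $X$ such that, with probability $1-o_T(1)$, the point $x+X$ is $T$-admissible and
\begin{equation}\label{newlevel}
\ell_i(x+X)=\widetilde\ell_i+o_T(1)\ \text{ for all }i,\qquad\widetilde\ell_i:=\ell_i(x)+(L-\lambda q)/2-u_i\cdot X.
\end{equation}
Furthermore,
\begin{equation}\label{gain}
\frac1d\,\EE\sum_i\psi_T(\widetilde\ell_i)\leq F_{T'}(x)-\frac\lambda{2d}\tr\bigl(P(A_{T'}(x)-F_{T'}(x)\Id)\bigr)+C(\lambda\eta+\lambda^2).
\end{equation}
Finally, there is $\xi\sim N(0,L\,\Id)$ such that $\xi-X$ is centered Gaussian conditionally on a $\sigma$-algebra that determines $X$.
\end{lemma}

\begin{proof}
Run a martingale $X_r$, $0\leq r\leq L$, from $0$ with covariance $\Sigma^{J(r)}$ per unit time, where $\Sigma:=\Id-\lambda P/L$. An index $i$ enters $J(r)$ forever when $u_i\cdot X_r$ reaches $\ell_i(x)+L/2+T/4-2$. This number is positive for large $T$. Put $X:=X_L$. Adding an integral of $(\Id-\Sigma^{J(r)})^{1/2}$ against an independent Brownian motion gives $\xi$, by L\'evy's theorem. In the same way, $X_r$ is dominated in the convex order by $N(0,r\Sigma)$ and by $N(0,r\,\Id)$.

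Let $R:=T'-r$. Then $\EE\sum_i\psi_R(\ell_i(x)+r/2-u_i\cdot X_r)\leq3d$. By \eqref{psilow}, a frozen index contributes at least $\eta e^{R/8}/C$ to this sum. Hence $\int_0^L\EE|J(r)|\,dr\leq C\eta^{-1}e^{-T/8}d$. The difference between $|x+X|^2-|x|^2$ and $\int_0^L\tr\Sigma^{J(r)}dr$ has mean zero and variance $O(T_d^2d)$. Together with \eqref{freeze}, this gives \eqref{newlevel}. Admissibility then follows from the freezing rule.

By the convex order, $\EE\psi_T(\widetilde\ell_i)$ is at most
$$
h_i(\lambda):=\EE f\Bigl(\ell_i(x)+(T'-\lambda q)/2+\sqrt{T'-\lambda|Pu_i|^2}\,g\Bigr).
$$
Here $h_i(0)=\psi_{T'}(\ell_i(x))$, and \eqref{psi} gives $h_i'\leq\bigl((q-|Pu_i|^2)/2+2\eta\bigr)h_i$. Integrating and summing over $i$, we obtain \eqref{gain}.
\end{proof}

The next statement shows that directions which stay isotropic under a long Gaussian step have almost no large inner products.

\begin{lemma}\label{ray}
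Let $\xi\sim N(0,L\,\Id)$, let $w_i:=\psi_T(t_i-u_i\cdot\xi)$ for some numbers $t_i$, and let $A:=\sum_iw_iu_iu_i^\top$ and $R:=(\Id+A)^{-1}$. Assume that $\EE\|A-v\,\Id\|_{\rm tr}\leq C\eta d$, where $0\leq v\leq2$. Let $\delta>0$. If $L$ is fixed and sufficiently large in terms of $\delta$ and $\eta$, then for large $d$ there is a random matrix $E$ with $\EE\|E\|_F^2\leq C\eta d$ and
$$
\bigl|\sqrt{w_iw_j}\,u_i^\top Ru_j-E_{ij}\bigr|\leq2\delta\sqrt{w_iw_j}\quad\text{for all }i,j.
$$
\end{lemma}

\begin{proof}
Put $\bar w_i:=\EE w_i$ and let $\PP_i$ have density $w_i/\bar w_i$. Under $\PP_i$, only the law of $u_i\cdot\xi$ changes. By \eqref{psi}, it lies stochastically between $N((1-\eta)L,L)$ and $N((1+\eta)L,L)$.

Let $0<|z|\leq1$ and $\mathcal E:=\{|z\cdot\xi|\geq\delta L|z|/2\}$. For large $L$ we have $\PP(\mathcal E)\leq\eta$, while $\PP_i(\mathcal E)\geq1/2$ whenever $|u_i\cdot z|\geq\delta$. Therefore,
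\begin{equation}\label{rare}
\sum_{i:\,|u_i\cdot z|\geq\delta}\bar w_i(u_i\cdot z)^2\leq2\,\EE\bigl(z^\top Az\,{\bf 1}_{\mathcal E}\bigr)\leq4\eta|z|^2+2z^\top\EE(A-v\,\Id)_+z.
\end{equation}

Fix $i$ and work under $\PP_i$. Replace the coordinate $u_i\cdot\xi$ by an independent $N(0,L)$ variable. The resulting vector $\xi'=\xi-su_i$ has law $N(0,L\,\Id)$. Mark by a prime the quantities evaluated at $\xi'$. With probability at least $1-\eta$, we have $0\leq s\leq3L$. In that case $w_j'\leq(1+o(1))w_j$ for all $j$, because $u_i\cdot u_j\geq-d^{-1/20}$. For $z:=Ru_i$ and $z':=R'u_i$,
$$
u_i^\top R'u_i-u_i^\top Ru_i=\sum_j(w_j-w_j')(u_j\cdot z)^2+(z-z')^\top(\Id+A')(z-z').
$$
The vectors $\bigl(\sqrt{w_j}\,u_j\cdot z\bigr)_j$ and $\bigl(\sqrt{w'_j}\,u_j\cdot z'\bigr)_j$ have norm at most $1$. By the last identity, their mean squared distance is at most $2\EE_i(u_i^\top R'u_i-u_i^\top Ru_i)+C\eta$. Moreover,
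$$
\sum_i\bar w_i\,\EE_i(u_i^\top R'u_i-u_i^\top Ru_i)=\tr\bigl(\EE(A-v\,\Id)\,\EE R\bigr)-\EE\tr\bigl((A-v\,\Id)R\bigr)\leq C\eta d.
$$

Now delete from the second vector the coordinates with $|u_j\cdot z'|\geq\delta$. Apply \eqref{rare} to the vectors $R'u_j$ and sum with weights $w_j'$. Since $R'A'R'\preceq\Id$, the deleted squared norms, averaged and summed with weights $\bar w_i$, amount to at most $C\eta d$. When $0\leq s\leq3L$, the remaining coordinates are at most $2\delta\sqrt{w_j}$ in absolute value. Hence we may take $E_{ij}$ to be the difference between $\sqrt{w_iw_j}\,u_i^\top Ru_j$ and the nearest point of $[-2\delta\sqrt{w_iw_j},2\delta\sqrt{w_iw_j}]$.
\end{proof}

\begin{proposition}\label{window}
Let $T$ be sufficiently large in terms of $\eta$. For large $d$, there are a $T$-admissible point $x_*$, an orthogonal projection $P$, and a set of indices $\cI$ such that the weights $w_i:=\psi_T(\ell_i(x_*))$ have the following properties.

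{\rm (a)} $\sum_iw_i\leq(c+C\sqrt\eta)d$, $\ \sum_{i\notin\cI}w_i\leq C\sqrt\eta\,d$, and $\ \tr(\Id-P)\leq C\sqrt\eta\,d$.

{\rm (b)} $\sum_{i\in\cI}w_iPu_iu_i^\top P\preceq(c+C\sqrt\eta)\Id$.

{\rm (c)} $\sqrt{w_iw_j}\,Pu_i\cdot Pu_j=E_{ij}+o(1)\sqrt{w_iw_j}$ uniformly in $i,j\in\cI$, where $\|E\|_F^2\leq C\sqrt\eta\,d$.
\end{proposition}

\begin{proof}
Let $v(T)$ be the limit in $d$ of the minimum of $F_T$ over the $T$-admissible points, and let $v:=\liminf_{T\to\infty}v(T)$. Lemma \ref{step} with $x=0$, $T'=T_d$, and $\lambda=0$ shows that $v\leq c$.

Suppose that $x$ is $T$-admissible and $F_T(x)\leq v+\eta^2$. Apply Lemma \ref{step} to pass from $T$ to $T/2$, with $\lambda=\eta$ and with the projection onto the positive eigenspace of $A_T(x)-F_T(x)\Id$. The left-hand side of \eqref{gain} is at least $v-o_T(1)$. Consequently, for large $T$,
\begin{equation}\label{iso}
\|A_T(x)-v\,\Id\|_{\rm tr}\leq C\eta d.
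\end{equation}

Given $\delta>0$, take $T'\geq2T$ with $v(T')\leq v+1/T$, so large that Lemma \ref{ray} applies to $L=T'-T$. Let $x$ minimize $F_{T'}$ over the $T'$-admissible points, and take $X$ and $\xi$ from Lemma \ref{step} with $\lambda=0$. Write $w_i(z):=\psi_T(\ell_i(x)+L/2-u_i\cdot z)$. With probability $1-o_T(1)$, we have $\sum_iw_i(X)\geq(v-o_T(1))d$. On the other hand,
$$
\EE\sum_iw_i(X)\leq\EE\sum_iw_i(\xi)\leq(v+o_T(1))d.
$$
Thus both means equal $(v+o_T(1))d$, and $\EE|\sum_iw_i(X)-vd|=o_T(1)d$.

Let $s_i^2$ be the conditional variance of $u_i\cdot(\xi-X)$. By \eqref{psi}, the conditional mean of $w_i(\xi)$ is at least $(1+s_i^2/4)w_i(X)$, and that of $(w_i(X)-w_i(\xi))_+$ is at most $2s_iw_i(X)$. The first bound gives $\EE\sum_iw_i(X)s_i^2=o_T(1)d$. The second, with the Cauchy--Schwarz inequality, then gives $\EE\sum_i|w_i(\xi)-w_i(X)|=o_T(1)d$.

It follows from \eqref{newlevel} and \eqref{iso} that $A:=\sum_iw_i(\xi)u_iu_i^\top$ satisfies the assumption of Lemma \ref{ray}. By Markov's inequality, there is an outcome for which $x_*:=x+X$ is $T$-admissible and each of the quantities
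$$
\sum_i|w_i-w_i(\xi)|,\qquad\|A-v\,\Id\|_{\rm tr},\qquad\|E\|_F^2
$$
is at most $C\eta d$. Let $P$ be the spectral projection of $A$ for $[0,v+\sqrt\eta]$ and let $\cI:=\{i:w_i\leq(1+\sqrt\eta)w_i(\xi)\}$. Then (a) and (b) hold. Comparing eigenvalues, we find that $\|A^{1/2}(P-(1+v)R)A^{1/2}\|_F^2\leq C\sqrt\eta\,d$. Hence Lemma \ref{ray} gives (c) with $O(\delta)$ in place of $o(1)$. Since $T$ does not depend on $\delta$, we may let $\delta$ tend to zero slowly with $d$.
\end{proof}

\section{Choice of a covariance}\label{cov}

The price of lowering a standard deviation from $1$ to $s$ will be $\kappa(s)^2$, where
$$
\kappa(s):=\begin{cases}1-s,&1/2\leq s\leq1,\\ 1/(4s),&0<s\leq1/2.\end{cases}
$$
We say that random numbers $\chi_i$ are {\it dominated} by non-random numbers $m_i$ if for every $\delta>0$ there is $\delta'>0$ such that, for large $d$ and every non-random set of indices $J$,
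$$
\PP\Bigl(\sum_{i\in J}(\chi_i-m_i)>\delta d\Bigr)\leq e^{-\delta'd}.
$$
In this section $u_i$ and $w_i$ denote general vectors and weights.

\begin{proposition}\label{edge}
Let $0<\eps,\sigma_0<1/2$ and $K:=(\eps\sigma_0)^{-C_0}$, where $C_0$ is a sufficiently large absolute constant. For every $K_1\geq1$, there is $\eps'>0$ such that the following holds.

For each $d$, let $u_1,\ldots,u_N\in\RR^d$, $N=O(d)$, have norm at most $1$, and let the weights $w_i$ lie between two positive constants. Suppose that $\sum_iw_iu_iu_i^\top\preceq2\,\Id$ and $\sqrt{w_iw_j}\,u_i\cdot u_j=E_{ij}+o(1)$ uniformly, where $\|E\|_F^2\leq\eps'^2d$. Let $\cN$ be a random set of indices, and let $\sigma_i\in[\sigma_0,1)$, $i\in\cN$, be random and bounded away from $1$. Assume that the numbers ${\bf 1}_{i\in\cN}$ are dominated by $K_1w_i$, and that the numbers $\kappa(\sigma_i)^2{\bf 1}_{i\in\cN}$ are dominated by $mw_i$, where $m$ is a constant with $m\sum_iw_iu_iu_i^\top\preceq\Id$.

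Then, with probability tending to $1$, there is a matrix $\Sigma$ such that
$$
0\preceq\Sigma\preceq K\,\Id,\qquad\tr\Sigma\geq(1-3\eps)d,\qquad u_i^\top\Sigma u_i\leq\sigma_i^2\quad(i\in\cN).
$$
\end{proposition}

It is important that $K$ does not depend on $K_1$, and that $\eps'$ depends neither on $N/d$ nor on the range of the weights.

We need some notation. Consider sequences $X=(X_d)$ of random complex matrices of size $N+d$ with uniformly bounded operator norms. Rectangular matrices are regarded as blocks of these. Put $\tau(X):=\lim\EE\tr X_d/d$ and $\|X\|_p:=\tau(|X|^p)^{1/p}$, and identify sequences at $\|\cdot\|_2$-distance zero. This gives a finite von Neumann algebra, the tracial ultraproduct. An element is called measurable with respect to a $\sigma$-algebra if it has a measurable representative.

The sequences with a bounded number of non-zero entries in each row and column form a $*$-subalgebra. Let $\mathcal S$ be its weak closure, and let $[X]$ be the orthogonal projection of $X$ onto $\mathcal S$. We use the standard fact that this projection is a conditional expectation \cite{SS}. That is, it preserves positivity and $\tau$, contracts $\|\cdot\|_1$, $\|\cdot\|_2$, and the operator norm, and satisfies $[S_1XS_2]=S_1[X]S_2$ for $S_1,S_2\in\mathcal S$.

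Call $X$ {\it flat} if $\EE\sum_{i,j}|X_{ij}|^4=o(d)$. Then $[X]=0$ if and only if $X$ is flat. One implication is H\"older's inequality. For the other, the entries of $X$ of size at least $\delta$ form an element of $\mathcal S$, which must vanish if $[X]=0$. In particular, $[X]$ does not change when the probability space is enlarged. By Jensen's inequality, conditional means of flat elements are flat.

Let $\beta$ be a random diagonal $N\times N$ matrix with entries in a fixed finite subset of $[0,\infty)$. A {\it sample} is a non-random set $J$ of $o(d)$ indices, and $\cG_J$ is the $\sigma$-algebra generated by $\beta_j$, $j\in J$. Given countably many elements $Y_p$, every sample is contained in a sample $J$ that is {\it saturated} for them. This means that $\EE(Y_p|\cG_{J'})=\EE(Y_p|\cG_J)$ for all $p$ and all samples $J'\supset J$. Indeed, it suffices to maximize
$$
\sum_p2^{-p}\,\|\EE(Y_p|\cG_J)\|_2^2\,/\,(1+\|Y_p\|_2^2).
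$$
The supremum is attained by the union of slowly growing initial segments of a maximizing sequence.

\begin{lemma}\label{copies}
Let $J_0$ be a sample and let $U$ be a bounded $\cG_{J_0}$-measurable $N\times d$ matrix. There is a sample $J\supset J_0$ with the following property. Let $\beta,\beta'$ be conditionally independent copies given $\cG_J$, let $\zeta\notin\RR$, and let $R:=(U^\top\beta U-\zeta)^{-1}$ and $R':=(U^\top\beta'U-\zeta)^{-1}$. Then for every $\cG_J$-measurable $X$,
\begin{equation}\label{ident}
[XRU^\top]-[XR'U^\top]=[XR'U^\top](\beta'-\beta)[URU^\top].
\end{equation}
\end{lemma}

\begin{proof}
Put $Y_0:=U^\top$ and $Y_{p+1}:=U^\top\beta(UY_p-[UY_p])$. Choose $J\supset J_0$ saturated for the elements $Y_p$. We claim that $[XY_p]$ is $\cG_J$-measurable whenever $X$ is.

Fix $q\in(0,1)$. Define $\widehat Y_p$ by the same recursion, but at each step multiply every $\beta_j$ by a fresh independent variable that equals $1/q$ with probability $q$ and $0$ otherwise. We show by induction that $X(\widehat Y_p-Y_p)$ is flat for every $X$ defined on the original probability space. The induction hypothesis gives $[U\widehat Y_p]=[UY_p]$, so that
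$$
X(\widehat Y_{p+1}-Y_{p+1})=XU^\top\beta U(\widehat Y_p-Y_p)+H(\widehat\beta-\beta)D,
$$
where $H:=XU^\top$ and $D:=U\widehat Y_p-[U\widehat Y_p]$. The first term and $D$ are flat. The diagonal entries of $\widehat\beta-\beta$ are conditionally independent, centered, and bounded. Hence the expected sum of fourth powers of the entries of the second term is at most a constant times
$$
\EE\sum_{i,l}\Bigl(\sum_j|H_{ij}|^2|D_{jl}|^2\Bigr)^2\leq\EE\Bigl(\|H\|^4\sum_{j,l}|D_{jl}|^4\Bigr)=o(d),
$$
where we used the Schur test. This completes the induction.

Let $X$ be $\cG_J$-measurable. Then $[XY_p]=[X\widehat Y_p]$ depends only on $\cG_J$, the fresh variables, and the $\beta_j$ with a non-zero multiplier. Fix a typical value of the fresh variables and let $q\to0$ slowly. We obtain a sample $J'\supset J$ such that $[XY_p]$ is $\cG_{J'}$-measurable. Now take the conditional mean of the flat element $XY_p-[XY_p]$. This gives
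$$
[XY_p]=[X\,\EE(Y_p|\cG_{J'})]=[X\,\EE(Y_p|\cG_J)],
$$
which proves the claim.

For large $|\zeta|$, put $Y:=-\sum_p\zeta^{-p-1}Y_p$ and $\Gamma:=[UY]$. The recursion gives $Y=RU^\top(1+\beta\Gamma)$. By the claim, $\Gamma$ and $[XY]$ are the same for both copies. Therefore,
$$
[XRU^\top](1+\beta\Gamma)=[XR'U^\top](1+\beta'\Gamma),\qquad[URU^\top](1+\beta\Gamma)=\Gamma.
$$
The second relation shows that $1+\beta'\Gamma=\bigl(1+(\beta'-\beta)[URU^\top]\bigr)(1+\beta\Gamma)$. Since $1+\beta\Gamma$ is invertible, \eqref{ident} follows for large $|\zeta|$. Both sides are analytic off the real axis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{edge}]
{\it Step 1: duality.} Let $K_2:=(K/(\eps\sigma_0))^2$. By the minimax theorem,
$$
\max_{0\preceq\Sigma\preceq K\Id}\Bigl(\tr\Sigma-K_2\sum_{i\in\cN}(u_i^\top\Sigma u_i-\sigma_i^2)_+\Bigr)=\min_{\beta\in[0,K_2]^{\cN}}\Bigl(\sum_i\beta_i\sigma_i^2+K\tr(\Id-A)_+\Bigr),
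$$
where $A:=\sum_i\beta_iu_iu_i^\top$. Suppose that this value is at least $(1-\eps)d$. For a maximizer $\Sigma$, at most $\eps d/K$ indices in $\cN$ have $u_i^\top\Sigma u_i>(1+\eps)\sigma_i^2$. Freezing them and dividing by $1+\eps$ gives the required matrix.

Assume, therefore, that the value is below $(1-\eps)d$ with probability bounded away from zero, and condition on this event. Domination is preserved. Round a minimizer up to a sufficiently fine fixed grid in $[0,K_2]$ and extend it by zero outside $\cN$. Then
\begin{equation}\label{dual}
\sum_i\beta_i\sigma_i^2\leq(1-3\eps/4)d,\qquad\tr(\Id-A)_+\leq d/K,\qquad\tr A\leq d/\sigma_0^2.
\end{equation}

Choose a sample $J_0$ saturated for $\beta$. Let $P_0$ be the spectral projection of $\EE(A|\cG_{J_0})$ for $[0,K_3]$, where $K_3:=4/(\eps\sigma_0^2)$. Then $\tau(P_0)\geq1-\eps/4$. Let $U$ have rows $(P_0u_i)^\top$ and put $V:=\beta^{1/2}U$. From now on $A:=V^\top V$, and all $d\times d$ matrices are regarded as operators on the range of $P_0$. Relations \eqref{dual} survive this compression.

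Take $J$ from Lemma \ref{copies} and denote by a bar the conditional mean given $\cG_J$. Let $W$ and $\Lambda$ be the diagonal matrices with entries $w_i$ and $\kappa(\sigma_i){\bf 1}_{i\in\cN}$. The $\sigma$-algebra $\cG_J$ has $e^{o(d)}$ atoms. For each atom, apply domination to the set of indices at which the conditional mean exceeds its bound, and take a union bound. We obtain, in the ultraproduct,
\begin{equation}\label{means}
\bar\beta\preceq K_1K_2W,\qquad U^\top\overline{\Lambda^2}\,U\preceq P_0,\qquad\bar A\preceq K_3P_0.
\end{equation}

{\it Step 2: independent matrices.} Let $H$ be a $d\times N$ matrix that is conditionally independent of $\beta$ given $\cG_J$. We claim that
\begin{equation}\label{cross}
\|[VH]\|_2\leq2\sqrt{K_1K_2}\,\eps'^{1/3}\|H\|.
\end{equation}
Let $U_0$ have rows $\sqrt{w_i}\,u_i^\top$ and put $X:=[U_0P_0H]$. By assumption, $\|[U_0U_0^\top]\|_2\leq\eps'$ and $\|X\|\leq\sqrt2\|H\|$. Since $H$ has rank at most $d$,
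$$
\|X\|_2^4=|\tau(X^*U_0P_0H)|^2\leq\|H\|^2\,\tau\bigl([U_0U_0^\top]XX^*\bigr)\leq\sqrt2\,\eps'\|H\|^3\|X\|_2.
$$
Also, $\|[VH]\|_2^2=\tau(\bar\beta W^{-1}XX^*)\leq K_1K_2\|X\|_2^2$. This proves \eqref{cross}.

{\it Step 3: an equation for the resolvent.} Let $z:=1-\eps/4$, $\zeta:=z+iK^{-1/4}$, and $R:=(A-\zeta)^{-1}$. Let $Y$ be $\cG_J$-measurable with $\|Y\|\leq K_3+1$. The operator norms of $R$, $RV^\top$, and $VRV^\top$ are at most $CK^{1/4}$. Take three conditionally independent copies $\beta,\beta',\beta''$. Apply \eqref{ident} with $X=UY$ to the pairs $(\beta,\beta')$ and $(\beta',\beta'')$, and multiply by $\beta^{1/2}$ on both sides:
\begin{align*}
[VYRV^\top]&=[VYR'V^\top]\bigl(1-[VRV^\top]\bigr)+[VYR'V'^\top][V'RV^\top],\\
[VY(R'-R'')V^\top]&=[VYR''V''^\top][V''R'V^\top]-[VYR''V'^\top][V'R'V^\top].
\end{align*}
By \eqref{cross}, the factors $[VYR'V'^\top]$, $[VYR''V''^\top]$, and $[V'R'V^\top]$ tend to zero in $\|\cdot\|_2$ with $\eps'$. By \eqref{means}, the factors multiplying them are bounded in $\|\cdot\|_2$ in terms of $K$ and $K_3$. Thus $VY(R'-R'')V^\top$ is the sum of a flat element and an element small in $\|\cdot\|_1$. Averaging over $\beta''$ shows that the same is true of $VY(R'-\bar R)V^\top$. Hence, if $\eps'$ is small enough in terms of $\eps,\sigma_0,K_1$, then
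\begin{equation}\label{eqn}
\bigl\|[VYRV^\top]-[VY\bar RV^\top]\bigl(1-[VRV^\top]\bigr)\bigr\|_1\leq1/K.
\end{equation}

{\it Step 4: passage to a positive resolvent.} Put $Q:=(\max(A,1)-z)^{-1}$. The operator norms of $Q$, $QV^\top$, and $VQV^\top$ are at most $4/\eps$. At an eigenvalue $t$ of $A$, the corresponding eigenvalue of $(1+A)(R-Q)$ has modulus at most $C\eps^{-2}(K^{-1/4}+K^{1/4}(1-t)_+)$. By \eqref{dual},
\begin{equation}\label{RQ}
\|(1+A)(R-Q)\|_2\leq C\eps^{-2}K^{-1/4}.
\end{equation}

Call a number {\it moderate} if it is at most $(\eps\sigma_0)^{-C}$, and {\it negligible} if it is at most $(\eps\sigma_0)^{-C}K^{-1/C}$. Here $C$ does not depend on $C_0$. Let $\nu(X)$ be the infimum of $\|X_1\|_1+\operatorname{rk}X_2$ over the decompositions $X=X_1+X_2$, where $\operatorname{rk}$ is the value of $\tau$ on the range projection. The function $\nu$ is subadditive. Truncating $H$ at height $t\geq1$, and splitting off the range of $X_2$, we get respectively
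\begin{equation}\label{nu}
\nu(HX)\leq t\,\nu(X)+\|H\|_1/t,\qquad\|X\|_1\leq\nu(X)+\|X\|_2\,\nu(X)^{1/2}.
\end{equation}
Write $X\approx X'$ if $\nu(X-X')$ is negligible. This relation survives multiplication, on either side, by an element whose operator norm or $\|\cdot\|_1$-norm is moderate.

The norm $\|V\|_2$ is moderate. By \eqref{means}, \eqref{RQ}, and the Cauchy--Schwarz inequality, $VY(R-Q)V^\top$ and $VY(\bar R-\bar Q)V^\top$ have negligible $\|\cdot\|_1$-norm, and $VY\bar RV^\top$ has moderate $\|\cdot\|_1$-norm. So \eqref{eqn} becomes
\begin{equation}\label{eqnQ}
[VYQV^\top]\approx[VY\bar QV^\top]\bigl(1-[VQV^\top]\bigr).
\end{equation}
Let $\Gamma:=[V\bar QV^\top]\succeq0$, $\Xi:=(1+\Gamma)^{-1}$, and $\Gamma_0:=[VV^\top]$. The choice $Y=P_0$ in \eqref{eqnQ} gives $1-[VQV^\top]\approx\Xi$.

Since $Q\succeq(1+A)^{-1}$, the operator Jensen inequality gives $\bar Q\succeq(1+K_3)^{-1}P_0$. From now on let $Y:=\bar Q^{-1}$. Then \eqref{eqnQ} gives $[VYQV^\top]\approx\Gamma_0\Xi$. Both sides have moderate $\|\cdot\|_2$-norm; for the right side this follows from $\Gamma_0\preceq\|Y\|\Gamma$. By \eqref{nu}, their traces differ by a negligible amount. We have $QA=P_0+zQ-Q(1-A)_+$ and $\tau(YQ)=\tau(P_0)$. Hence, for large $C_0$,
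\begin{equation}\label{lower}
\tau(\Gamma_0\Xi)\geq\tau(Y)+z\,\tau(P_0)-\eps/8\geq\tau(Y)+1-5\eps/8.
\end{equation}

{\it Step 5: the opposite inequality.} Let $V_1:=\Lambda U$ and $G:=[V_1V_1^\top]$. Let $D$ be the diagonal matrix equal to $\beta^{1/2}\Lambda^{-1}$ on $\cN$ and to zero elsewhere. Then $V=DV_1$. For $Z:=\Xi DG^{1/2}\in\mathcal S$,
$$
\tau(\Gamma_0\Xi)=\tau(Z^*DG^{1/2})=\tau(Z^*Z)+\tau(Z^*\Gamma Z).
$$
Write $\sqrt t=\varphi(t)^{1/2}+t\,h(t)$, where $\varphi(t):=t(1-\sqrt t)_+^2$ and $h(t):=\min(1,t^{-1/2})$. Since $V_1V_1^\top=V_1\bar Q^{1/2}Y^{1/2}V_1^\top$, the Cauchy--Schwarz inequality gives
\begin{align*}
2|\tau(Z^*D\varphi(G)^{1/2})|&\leq\tau(Z^*Z)+\tau(D^2\varphi(G)),\\
2|\tau(Z^*DGh(G))|=2|\tau(Z^*VV_1^\top h(G))|&\leq\tau(Z^*\Gamma Z)+\tau(V_1YV_1^\top).
\end{align*}
By \eqref{means}, $\tau(V_1YV_1^\top)\leq\tau(Y)$. Adding the two inequalities, we obtain
$$
\tau(\Gamma_0\Xi)\leq\tau(Y)+\tau(D^2\varphi(G)).
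$$
The function $\widehat\varphi(t):=\varphi(\min(t,1/4))$ is a concave non-decreasing majorant of $\varphi$, and $\widehat\varphi(\kappa(s)^2)=s^2\kappa(s)^2$. The diagonal of $G$ equals that of $V_1V_1^\top$, so it is at most $\Lambda^2$. Apply Jensen's inequality to each diagonal entry of $\varphi(G)$ and use \eqref{dual}:
$$
\tau(D^2\varphi(G))\leq\lim\frac1d\,\EE\sum_i\beta_i\sigma_i^2\leq1-3\eps/4.
$$
This contradicts \eqref{lower}.
\end{proof}

\section{Proof of Theorems \ref{cover}, \ref{polar}, and \ref{hole}}\label{proofs}

We begin with the one-dimensional diffusion to which every level will be compared. A {\it test function} is a non-negative convex Lipschitz function on $\RR$ that is $O(e^{-qt})$ as $t\to\infty$ for some $q>1$. We use the following known fact \cite{EJS,Hob}. Suppose a diffusion on $\RR$ has constant drift and a bounded Lipschitz diffusion coefficient that is bounded away from zero. Then its semigroup preserves convexity and does not increase Lipschitz constants. At positive times it gives a classical solution of the backward equation.

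Let $0<a<1/10$ and $S\geq2$. For $t\geq1/2$, let $p=p(t)\in(0,1/2]$ solve $t=p-\ln2p$. Define
$$
M(t):=\begin{cases}(1-p)/(2p),&t\geq1/2,\\2t^2,&1/S\leq t\leq1/2,\\2S^{-2}e^{2St-2},&t\leq1/S,\end{cases}
\qquad M_1(t):=\int_{-\infty}^tM(t')\,dt'.
$$
The function $M$ is $C^1$. The quotient $s^2:=M/M'$ equals $(1-p)^2$, $t/2$, and $1/(2S)$ on the three intervals. In particular, $M_1\leq M\leq M'$. Also $e^t-2\leq M\leq e^t$. Put
$$
\sigma^2:=s^2\bigl(1-2a(1-M_1/M)\bigr),\qquad\text{so that}\qquad1/(4S)\leq\sigma^2<1.
$$
Let $Q_r$ be the semigroup of the diffusion with coefficient $\sigma$ and drift $1/2-a$.

\begin{lemma}\label{profile}
For every test function $\chi$ and $0\leq r\leq S$,
\begin{equation}\label{onedim}
e^{-aS}\int_\RR Q_r\chi(t)\,e^t\,dt\leq\int_\RR\chi\,dM+e^{-aS}\bigl(2\chi(0)+3\sqrt S\Lip\chi\bigr).
\end{equation}
Moreover, there is a test function $\chi_1\geq\kappa(\sigma)^2$ with $\int\chi_1\,dM\leq1/2+Ca$ and $\chi_1(0)+\Lip\chi_1\leq CS^2$.
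\end{lemma}

\begin{proof}
Let $h:=Q_r\chi$, which is again a test function. We have $\sigma^2M'=(1-2a)M+2aM_1$. Integration by parts gives
$$
\int\Bigl(\frac{\sigma^2}2h''+\bigl(\tfrac12-a\bigr)h'\Bigr)dM=a\int h''M_1\,dt=a\int h\,dM.
$$
Hence $\int h\,dM=e^{ar}\int\chi\,dM$. Furthermore,
$$
\int he^t\,dt-\int h\,dM=\int|h'|(e^t-M)\,dt\leq\Lip\chi+2h(0),
$$
and $h(0)\leq\chi(0)+\sqrt S\Lip\chi$. This proves \eqref{onedim}.

The function $\kappa(s)^2$ equals $p^2$ on $[1/2,\infty)$ and $1/(8t)$ on $[1/S,1/2]$. Its derivative is $-2p^2/(1-p)$ and $-1/(8t^2)$ there, so it is convex on $[1/S,\infty)$. Continue it linearly to the left and call the result $\chi_0$. Then $\chi_0\geq\kappa(s)^2$, and the three intervals contribute
$$
\int\chi_0\,dM=\frac14+\Bigl(\frac14-\frac1{2S}\Bigr)+\frac3{8S}\leq\frac12.
$$
Finally, $\kappa(\sigma)\leq(1+Ca)\kappa(s)+Ca(1-M_1/M)$, and $1-M_1/M\leq C(1+t)e^{-t}$ for $t\geq1$. So we may take $\chi_1:=(1+Ca)\chi_0+Ca\ln(1+e^{-3t/2})$.
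\end{proof}

\begin{proof}[Proof of Theorem \ref{hole}]
We construct a point satisfying \eqref{goal}. The parameters are chosen in the order $a,S,H,\eta,T,H_1$, with $a,\eta$ small and the others large, and then $d\to\infty$. Put $\eps:=b^2/(20S)$ and $\sigma_0:=(4S)^{-1/2}$, and take $K$ from Proposition \ref{edge}. Note that $K$ is polynomial in $S$.

Let $\widetilde\sigma$ be a Lipschitz function with $\sigma\leq\widetilde\sigma\leq\sqrt K$ that equals $\sigma$ on $(-\infty,H]$ and $\sqrt K$ on $[H+1,\infty)$. Let $\widetilde Q_r$ be the semigroup with $\widetilde\sigma$ in place of $\sigma$. Take $x_*,P,\cI,w_i$ from Proposition \ref{window}, and put $t_i:=\ell_i(x_*)\geq-T/4$ and $\cI_0:=\{i\in\cI:t_i\leq H_1\}$. On $\cI_0$ the weights lie between two positive constants, so $|\cI_0|=O(d)$. Hence there is a projection $P_1$ of corank at most $\eps d/T$ on whose range $\sum_{i\in\cI_0}u_iu_i^\top$ is bounded uniformly in $d$.

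{\it The martingale.} We define $X_r$, $0\leq r\leq T+S$, with $X_0=0$, and write
$$
z_i(r):=t_i+r/2+a\min(S,T+S-r)-u_i\cdot X_r.
$$
An index is frozen forever when $u_i\cdot X_r$ reaches the positive number $t_i+(T+S)/2+2b$. Thus $z_i(T+S)\geq-2b$ for every $i$, with equality for the frozen indices.

For $r\leq T$, the covariance before freezing is $P_1$. For $r\geq T$, let $\mu(r)$ be the maximum of $\tr\Sigma$ under the constraints
\begin{equation}\label{constr}
0\preceq\Sigma\preceq KP,\qquad u_i^\top\Sigma u_i\leq\widetilde\sigma(z_i(r))^2\quad\text{for all }i.
\end{equation}
The covariance before freezing is $1-\eps$ times a maximizer. We update it whenever $(r,X_r)$ has moved by a sufficiently small amount. Since $\widetilde\sigma$ is Lipschitz and bounded below, this covariance satisfies \eqref{constr} and has trace at least $(1-2\eps)\mu(r)$ at all times.

{\it Comparison of the levels.} Let $n_{i,r}$ be the density of $N(t_i+r/2,r)$ and let $q(t):=n_{i,r}(t)e^{-t}$. Then $\psi_r(t_i)=\int kq$. We have $q(t+t')+q(t-t')\geq2q(t)e^{-t'^2/(2r)}$ and $k(t+t')\geq e^{-\eta|t|}k(t')$. Consequently,
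\begin{equation}\label{density}
n_{i,r}(t)\leq(1+o_T(1))\,\psi_r(t_i)\,e^{t+\eta|t|},\qquad T/2\leq r\leq T,\quad t\in\RR.
\end{equation}

Fix a test function $\chi$ and a time $r\in[T,T+S]$. Evolve $\chi$ backward from time $r$, first by $\widetilde Q$ down to time $T$ and then by Brownian motion with drift $1/2$. The resulting functions are convex, and the variance rate of $z_i$ never exceeds that of the comparison process. By It\^o's formula, evaluating them along $z_i$ gives a supermartingale with final value $\chi(z_i(r))$ and initial value
$$
m_i(\chi):=\int\widetilde Q_{r-T}\chi(t)\,n_{i,T}(t-aS)\,dt.
$$
For any subset of $\cI_0$, the sum of these supermartingales has quadratic variation $O(d)$, by the choice of $P_1$ and Proposition \ref{window}(b). Thus $\EE\chi(z_i(r))\leq m_i(\chi)$ for all $i$. By the exponential martingale inequality, the numbers $\chi(z_i(r))$, $i\in\cI_0$, are dominated by $m_i(\chi)$.

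We use the function $\chi_1$ from Lemma \ref{profile}, the function $\chi_2(t):=(-b-t)_+$, and the function $\chi_3$ equal to $e^{-\gamma t}$ for $t\geq-1$ and continued linearly to the left. As $H\to\infty$, $\widetilde Q_{r-T}\chi\to Q_{r-T}\chi$ locally uniformly. These functions have at most linear growth at $-\infty$ and are $O(e^{-qt})$ at $+\infty$ for some $q>1$, uniformly in $H$ and $r$. By \eqref{density}, \eqref{onedim}, and dominated convergence, our choice of $H,\eta,T$ can ensure that
\begin{equation}\label{mi}
m_i(\chi)\leq w_i\Bigl(\int\chi\,dM+e^{-aS}\bigl(2\chi(0)+4\sqrt S\Lip\chi\bigr)\Bigr),\qquad\chi\in\{\chi_1,\chi_2,\chi_3\}.
\end{equation}

{\it Loss of trace.} Each frozen index contributes $b$ to $\sum_i\chi_2(z_i(T+S))$, and $\int\chi_2\,dM\leq e^{-2bS}$. By \eqref{mi}, the expected number of frozen indices is at most $\eps d/K$ for large $S$.

For $T/2\leq r\leq T$, relations \eqref{psi} give $\psi_r\leq e^{2\eta(T-r)}\psi_T$. By the convex order and \eqref{density}, the expected number of indices frozen by time $r$ is at most
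$$
\sum_i\int\bigl(1-(T+S-r)/2-t\bigr)_+n_{i,r}(t)\,dt\leq Cd\,e^{-(T+S-r)/4}.
$$
This number is non-decreasing in $r$. So the expected total loss of trace on $[0,T]$, compared with the rate $d$, is at most $2\eps d$.

Now let $r\geq T$. Put $\cN:=\{i\in\cI_0:z_i(r)\leq H+1\}$ and $\sigma_i:=\sigma(z_i(r))$. For $\chi_4(t):=(H+2-t)_+$, inequality \eqref{density} gives $m_i(\chi_4)\leq K_1w_i$, where $K_1$ does not depend on $\eta$ or $T$. By \eqref{mi}, the numbers $\kappa(\sigma_i)^2{\bf 1}_{i\in\cN}$ are dominated by $(1/2+Ca)w_i$. Since $c<2$, we may assume that
$$
(1/2+Ca)(c+C\sqrt\eta)\leq1.
$$
For small $\eta$, Proposition \ref{window} shows that Proposition \ref{edge} applies to the vectors $Pu_i$, $i\in\cI_0$. It applies uniformly in $r$, because $r$ is allowed to depend on $d$.

Compress the resulting matrix by $P$, and freeze the indices outside $\cI_0$ with $z_i(r)\leq H+1$. This gives a matrix satisfying \eqref{constr}. Compression lowers the trace by at most $CK\sqrt\eta\,d$. The expected number of the additional indices outside $\cI$ is at most $CK_1\sqrt\eta\,d$. If $t_i>H_1$, then
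$$
\PP(z_i(r)\leq H+1)\leq\exp\Bigl(-\frac{(t_i-H-1)^2}{2K(T+S)}\Bigr)\leq\eta w_i
$$
for large $H_1$, by \eqref{psilow}. Hence $\EE(d-\mu(r))_+\leq4\eps d$ when $\eta$ is small. Taking into account the factor $1-2\eps$ and the frozen indices, the expected loss of trace on $[T,T+S]$ is at most $7\eps Sd$. We may assume that the trace never exceeds $d$, since scaling the covariance down preserves \eqref{constr}.

{\it Conclusion.} Put $x:=x_*+X_{T+S}$ and
$$
\Delta:=\frac{T+S}2-\frac{|x|^2-|x_*|^2}{2d},\qquad\text{so that}\qquad\ell_i(x)=z_i(T+S)-\Delta.
$$
Up to a martingale term of variance $o(1)$, the quantity $\Delta$ is the total loss of trace divided by $2d$. So $\EE|\Delta|\leq b^2$, and $|\Delta|\leq b$ with probability at least $1-b$. On this event, the first two conditions in \eqref{goal} hold.

As $S\to\infty$, the integral $\int\chi_3\,dM$ tends to $\Phi(\gamma)$; on $[1/2,\infty)$ this is seen by taking $p$ as the variable. By \eqref{mi} and Proposition \ref{window}(a),
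$$
\EE\sum_ie^{-\gamma z_i(T+S)}\leq(c\,\Phi(\gamma)+b)\,d.
$$
Some outcome with $|\Delta|\leq b$ therefore satisfies the third condition as well.
\end{proof}

\begin{proof}[Proof of Theorems \ref{cover} and \ref{polar}]
The constant $\Theta_d$ is the infimum of the densities of periodic coverings \cite{Rog}. Dilate a periodic covering of density $\theta$ so that it has $cd/V_d$ centers per unit volume. The radius $\rho$ of its balls then satisfies $\rho^d=\theta/(cd)$. Theorem \ref{hole} gives $\theta\geq ce^{-b}d$ for large $d$. Letting $c\to2$ and $b\to0$ proves Theorem \ref{cover}.

Given $\omega_N\subset[0,1]^d$, the potential of $\omega_N+\mathbb Z^d$ is everywhere at least $P_{\gamma d}(\omega_N,[0,1]^d)$. Dilate this configuration in the same way. Theorem \ref{hole} gives
$$
\Bigl(\frac{cd}{V_dN}\Bigr)^\gamma P_{\gamma d}(\omega_N,[0,1]^d)\leq(c\,\Phi(\gamma)+b)\,d.
$$
Theorem \ref{polar} now follows from the first relation in \eqref{limits}.
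\end{proof}

\section{Appendix}

It remains to justify the choice of the point $y$ in Section \ref{start}.

\begin{proof}[Proof of Lemma \ref{local}]
Choose $y$ uniformly modulo the period lattice. The expected number of points of $\omega$ within distance $r$ of $y$ is $cd\,r^d$, and $a_i=d\sinh\ln|p_i-y|$. By Markov's inequality, the bound $a_i\geq-2\ln d$ and the bound for the remaining points hold with probability $1-o(1)$. On $[-2\ln d,\infty)$ the numbers $a_i$ have intensity at most $(1+o(1))cd\,e^t$. By \eqref{psi}, their contribution to $\sum_i\psi_{T_d}(a_i)$ has mean at most $(c+o(1))d$. It thus suffices to prove that the bound for the inner products holds with probability $1-o(1)$.

Put $\lambda_p(y):=d(|p-y|^2-1)/2$ and $L:=d^{0.7}$. Let $\xi\sim N(0,L\,\Id)$ be independent of $y$, and let $y':=y-\xi/d$. Modulo the lattice, $y'$ is also uniform and independent of $\xi$. We have
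$$
\lambda_p(y')=\lambda_p(y)+\xi\cdot(p-y)+\frac{|\xi|^2}{2d},
$$
and $\bigl||\xi|^2/d-L\bigr|\leq d^{0.6}$ with probability $1-o(1)$. The points $p_i$ satisfy $\lambda_{p_i}(y)\leq2d^{0.6}$. The expected number of them with $\xi\cdot(p_i-y)>L/3$ is at most $cd\exp(d^{0.6}-L/20)=o(1)$. Hence, with probability $1-o(1)$, all $p_i$ belong to
$$
\omega':=\{p\in\omega:-2\ln d\leq\lambda_p(y')\leq L\},
$$
and, by Markov's inequality, $\sum_{p\in\omega'}e^{-\lambda_p(y')}\leq d^3$.

Suppose that $u_i\cdot u_j<-d^{-1/20}$, and write $p=p_i$ and $q=p_j$. The parallelogram law gives $|p+q-2y'|^2\leq2-d^{-1/20}$. At the same time,
$$
\xi\cdot(p+q-2y')\geq\lambda_p(y')+\lambda_q(y')+L-5d^{0.6}.
$$
Condition on $y'$. For a pair $p,q\in\omega'$ satisfying the first inequality, the exponential Markov inequality bounds the probability of the second by
$$
\exp\bigl(-\lambda_p(y')-\lambda_q(y')+5d^{0.6}-d^{0.65}/2\bigr).
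$$
The sum of these bounds over all pairs is $o(1)$.
\end{proof}

\end{document}
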